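\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathscr G}
\newcommand{\U}{\mathbf U}
\newcommand{\rg}{\mathrm{R}\Gamma}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\sol}{\otimes^{\blacksquare}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[The semistable conjecture without properness or smoothness]{The semistable conjecture in rigid geometry without properness or smoothness}
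\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a Zariski open subset of a quasi-compact rigid analytic variety, with arbitrary singularities. We prove that the period morphism from the $p$-adic \'etale cohomology of $U$ to its Hyodo--Kato cohomology is an isomorphism if and only if the \'etale cohomology is finite dimensional. For the comparison in degree $i$, finiteness in degrees $i$ and $i+1$ suffices. Over a $p$-adic field, finiteness in degree $i$ alone implies potential semistability. In particular, the semistable conjecture holds for all almost proper varieties, including relative cohomology and cohomology with compact support. Examples show that neither the second degree nor the quasi-compactness can be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article determines when the semistable conjecture holds for the \'etale cohomology of a Zariski open subset of a quasi-compact rigid analytic variety. The only obstruction turns out to be that this cohomology may be infinite dimensional.

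Throughout, $K$ is a complete discretely valued extension of $\Q_p$ with perfect residue field $k$, and $C$ is the completion of an algebraic closure $\overline K$. We put $\breve F=W(\bar k)[1/p]$ and $\G_L=\operatorname{Gal}(\overline K/L)$.

\subsection{Semistable conjecture for open and singular varieties}

The semistable conjecture of Fontaine and Jannsen predicts that $p$-adic \'etale cohomology and Hyodo--Kato cohomology become isomorphic over $B_{\st}$. Beilinson proved it for all algebraic varieties \cite{Bei}. In rigid geometry, after Scholze's de Rham comparison \cite{Sch}, it was proved by Colmez--Nizio\l\ for smooth proper varieties \cite{CN2} and by Bosco for all proper varieties \cite[Theorem 7.4]{Bos}. Shao proved it for the complement of a strict normal crossing divisor in a smooth proper variety \cite[Theorem 1.2]{Sha}, by reducing to the proper case through Gysin sequences.

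Less is known without a compactification. Kubrak--Prikhodko \cite{KP} obtain a crystalline comparison in a range of degrees, assuming a smooth model over $\OO_K$ whose integral de Rham cohomology is finitely generated in such a range. The general pro-\'etale form of the conjecture has been disproved by Colmez--Nizio\l--Shao \cite{CNS}.

An \emph{almost quasi-compact pair} $\U=(U,U')$ consists of a Zariski open subset $U$ of a quasi-compact rigid analytic variety $X$ over $C$, and a subset $U'\subset U$ which is Zariski locally closed in $X$. It is \emph{almost proper} if $X$ can be chosen proper, and \emph{defined over $K$} if $X,U,U'$ are. The cohomology of $\U$ is that of $U$ relative to $U'$. The main case is $U'=\emptyset$.

Let $B$ be the ring of Fargues--Fontaine and $B_{\log}=B[\log[p^\flat]]$. Bosco's work gives a period morphism, recalled in \S\ref{period}:
$$\alpha^i:H^i_{\et}(\U,\Q_p)\otimes_{\Q_p}B_{\log}[1/t]\longrightarrow \big(H^i_{\HK}(\U)\sol_{\breve F}B_{\log}\big)[1/t].$$
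The tensor product on the left is algebraic. The map $\alpha^i$ does not depend on $X$ and is functorial for all analytic morphisms.

\begin{theorem}\label{main}
Let $\U$ be an almost quasi-compact pair over $C$, and put $V^i=H^i_{\et}(\U,\Q_p)$.

(1) If $\alpha^i$ is bijective, then $V^i$ is finite dimensional.

(2) If $V^i$ is finite dimensional, then $\alpha^i$ is injective. If moreover $\U$ is defined over $K$, then $V^i$ is a potentially semistable representation of $\G_K$.

(3) If $V^i$ and $V^{i+1}$ are finite dimensional, then $H^i_{\HK}(\U)$ is finite dimensional and $\alpha^i$ is bijective. It induces an isomorphism
$$H^i_{\et}(\U,\Q_p)\otimes_{\Q_p}B_{\st}\simeq H^i_{\HK}(\U)\otimes_{\breve F}B_{\st}$$
compatible with $\varphi$ and $N$, and a filtered isomorphism $V^i\otimes_{\Q_p}B_{\dR}\simeq H^i_{B_{\dR}^+}(\U)[1/t]$. For $r\geq i$ there is an exact sequence
$$0\to H^i_{\et}(\U,\Q_p(r))\to\big(H^i_{\HK}(\U)\otimes_{\breve F}B_{\st}^+\big)^{N=0,\varphi=p^r}\to H^i_{B_{\dR}^+}(\U)/F^r\to0.$$
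These maps are $\G_K$-equivariant if $\U$ is defined over $K$.

In particular, all the $\alpha^i$ are bijective if and only if all the $V^i$ are finite dimensional.
\end{theorem}

Here $F^\bullet$ is the logarithmic filtration of Definition \ref{fil}. A special case is the analogue of Beilinson's theorem.

\begin{cor}\label{proper}
The conclusions of Theorem \ref{main}(3) hold in every degree for every almost proper pair. In particular, they hold for the cohomology, with or without compact support, of any Zariski open subset of any proper rigid analytic variety over $C$.
\end{cor}

\begin{rem}
(1) The compactly supported cohomology of $U$ means here the cohomology of $(X,X-U)$, with $X$ proper.

(2) Shao's theorem is the case where $X$ is smooth and proper, $X-U$ is a strict normal crossing divisor and $U'=\emptyset$. He uses an $F^{\mathrm{nr}}$-form of $H^i_{\HK}(U)$ and the syntomic period map. We do not compare the two period maps. Our proof does not use the proper case of the conjecture.

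(3) The schemes studied in \cite{KP} give quasi-compact varieties which are not proper and satisfy the hypothesis of (3) in a range of degrees. For suitable $k$, some of them satisfy it in all degrees.
\end{rem}

\subsection{Sharpness}

One would like to assume finiteness only in degree $i$, and to allow arbitrary rigid analytic varieties. Both extensions are false.

\begin{theorem}\label{sharp}
There exist smooth rigid analytic varieties over $\Q_p$ with the following properties.

(1) A quasi-compact surface $X$ such that $H^1_{\et}(X_C,\Q_p)$ is finite dimensional and $\alpha^1$ is not surjective.

(2) A partially proper surface $X$ such that $\rg_{\et}(X_C,\Z_p)=\Z_p$ and $H^1_{\HK}(X_C)$ has dimension one.

(3) A partially proper $X$ such that all $H^j_{\et}(X_C,\Z_p)$ are finitely generated, $H^2_{\et}(X_C,\Z_p)\simeq\Z_p$ and $H^2_{\HK}(X_C)=0$.
\end{theorem}

\subsection{The proof of the semistable conjecture}

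The \'etale cohomology of $\U$ is the cohomology of a complex of Banach sheaves on the Fargues--Fontaine curve. Away from the point $\infty$, this complex is given by Hyodo--Kato cohomology. We must show that finiteness forces its cohomology sheaves to be trivial bundles. This is not formal: the kernel of $C\widehat\otimes_{\Q_p}\OO\to i_{\infty*}C$ is a nonzero Banach sheaf without cohomology. Such sheaves can be excluded by a Galois action, but a variety over $C$ has none. We proceed in three steps.

\begin{itemize}
\item Modulo $p^n$, a finite diagram of affinoids descends to a finite extension of $K$. Hence a product of Galois groups acts on its ultrapower. A toric computation shows that this action passes to the ultrapower of \'etale cohomology.
\item This action and the classification of bundles on the curve give injectivity.
\item For surjectivity, we multiply a Hodge--Tate class by a root of unity of very large order and lift the product to a Frobenius eigenvector. The lift is Galois invariant up to an \'etale class. Tate's normalized trace then shows that the original class is a $C$-linear combination of \'etale classes.
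\end{itemize}

The last step is a quantitative form of the classical fact that $\theta:B_{\dR}^+\to C$ has no continuous equivariant section (see \cite{Fon}). Ultrapowers of perfectoid fields have been used for other purposes by Jahnke--Kartas \cite{JK}.

\subsection{Structure of the article}

Section 2 recalls the period morphism and constructs the Banach complexes attached to $\U$. Section 3 constructs the Galois action on their ultrapowers. Section 4 draws the consequences of finiteness. Section 5 proves the results stated above.

\subsection*{Notation and conventions}

Rigid analytic varieties are separated and paracompact. We put $\rg_{\et}(-,\Q_p)=(\mathrm R\lim_n\rg_{\et}(-,\Z/p^n))[1/p]$. The symbol $\sol$ is the solid tensor product, for which Fr\'echet spaces are flat. Injectivity and surjectivity of $\alpha^i$ refer to the underlying modules. Cohomology groups of Banach complexes are algebraic quotients.

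We fix $\varepsilon=(1,\zeta_p,\dots)$ and $\varpi=p^\flat$, and put $t=\log[\varepsilon]$ and $\xi=p-[\varpi]$. Almost mathematics refers to the maximal ideal $\mathfrak m$ of $\OO_C$.

\section{Preliminaries}

\subsection{Period rings}

A perfectoid algebra is $S=S^+[1/p]$, where $S^+$ is a $p$-torsion-free integral perfectoid $\OO_C$-algebra. For a compact interval $J\subset(0,\infty)$ with rational endpoints, let $B_J(S)$ be the ring of functions on the corresponding Fargues--Fontaine annulus over $S$, and let $B(S)=\lim_JB_J(S)$. We omit $S$ when $S=C$. If $A_J\supset A_{\inf}$ is a ring of definition of $B_J$, then
\begin{equation}\label{BJ}
B_J(S)=\big(W(S^{\flat+})\otimes_{A_{\inf}}A_J\big)^\wedge_p[1/p].
\end{equation}

Fix $I$ such that its annulus is a fundamental domain for $\varphi$ containing the zero of $\xi$ in its interior. For one of its ends $I'$, restriction and Frobenius give two maps $B_I(S)\to B_{I'}(S)$. The element $t$ is a unit in $B_{I'}$. It is a non-zero-divisor in $B_I(S)$, and $\theta:B_I(S)/t\simeq S$. The complex
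$$\Phi(S)=[B_I(S)\xrightarrow{\varphi-1}B_{I'}(S)]$$
computes the pro-\'etale cohomology of $\Q_p$ on $\Spa S$ \cite[Proposition II.2.5]{FS}.

For a perfect $\varpi$-torsion-free $\OO_{C^\flat}$-algebra $A$, put
$$P(A)=\big[[\varpi]^{-1}W(A)\xrightarrow{\varphi-1}[\varpi]^{-p}W(A)\big],$$
with the $p$-adic topology. Since $\varphi^{-1}$ is locally nilpotent on $A[1/\varpi]/\varpi^{-1}A$, the complex $P(A)/p$ is quasi-isomorphic to the Artin--Schreier complex of $A[1/\varpi]$. So $P(S^{\flat+})$ computes $\rg_{\et}(\Spa S,\Z_p)$, and the natural map of Banach complexes
\begin{equation}\label{ASW}
P(S^{\flat+})[1/p]\longrightarrow\Phi(S)
\end{equation}
is a quasi-isomorphism.

We use the following facts from \cite{FF}. The complement of $\infty$ in the algebraic Fargues--Fontaine curve is the spectrum of the principal ideal domain $B_e=B[1/t]^{\varphi=1}$. Every coherent sheaf on the curve is the sum of a torsion sheaf and of bundles $\OO(\lambda)$. Nonzero torsion sheaves and the $\OO(\lambda)$ with $\lambda>0$ have infinite dimensional $H^0$, the $\OO(\lambda)$ with $\lambda<0$ have no sections, and $H^0(\OO)=\Q_p$. The map $\theta:B^{\varphi=p}\to C$ is surjective, and $B_e/\Q_p=B_{\dR}/B_{\dR}^+$.

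\subsection{Hyodo--Kato cohomology and the period morphism}\label{period}

Let $\nu$ be the projection from the v-site to the \'eh-site of \cite{Guo}. Bosco defines $\rg_B(U)=\rg_{\mathrm{\acute eh}}(U,L\eta_t\mathrm R\nu_*\mathbb B)$, and likewise $\rg_{B_{\dR}^+}(U)$. He also extends the Hyodo--Kato cohomology of Colmez--Nizio\l\ to singular varieties, with values in solid $(\varphi,N)$-modules over $\breve F$.

\begin{theorem}[{\cite[Theorems 1.4 and 3.14]{Bos}}]\label{bosco}
Let $U$ be a connected rigid analytic variety over $C$.

(1) There is a natural $\varphi$-equivariant isomorphism $\rg_B(U)\simeq(\rg_{\HK}(U)\sol_{\breve F}B_{\log})^{N=0}$.

(2) There are natural isomorphisms
$$\rg_B(U)\otimes^{L\blacksquare}_BB_{\dR}^+\simeq\rg_{B_{\dR}^+}(U),\qquad \rg_{\HK}(U)\sol_{\breve F}C\simeq\rg_{\dR}(U).$$

(3) If $U=U_{0,C}$ with $U_0$ over $K$, then $\rg_{B_{\dR}^+}(U)\simeq\rg_{\dR}(U_0)\sol_KB_{\dR}^+$. This isomorphism and the one in (1) are $\G_K$-equivariant.

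(4) If $U$ is quasi-compact, $N$ is nilpotent, with index bounded in terms of $\dim U$.
\end{theorem}

Let $\U$ be an almost quasi-compact pair. By (4) and the Milnor sequence, $N$ is nilpotent on each $H^i_{\HK}(\U)$. Since $B_{\log}$ is a polynomial ring over $B$ on which $N$ is, up to sign, the derivative, we get
\begin{equation}\label{HB}
H^i_B(\U)\simeq H^i_{\HK}(\U)\sol_{\breve F}B,\qquad H^i_B(\U)\otimes_BB_{\log}=H^i_{\HK}(\U)\sol_{\breve F}B_{\log}.
\end{equation}
In particular $H^i_B(\U)$ has no $t$-torsion, $H^i_B(\U)/\xi\simeq H^i_{\dR}(\U)$, and $H^i_{B_{\dR}^+}(\U)=H^i_B(\U)\sol_BB_{\dR}^+$.

Call a map of $B$-modules a \emph{$t$-isogeny} if its kernel and cokernel are killed by a power of $t$. Such a map has an inverse up to a power of $t$. By \cite[Lemmas 6.9 and 6.10]{BMS}, there are natural maps in both directions between $H^i_B(\U)$ and $H^i_v(\U,\mathbb B)$ whose composites are $t^i$. The first one identifies these modules after inverting $t$. This gives
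\begin{equation}\label{per}
V^i\longrightarrow H^i_v(\U,\mathbb B)\longrightarrow t^{-i}H^i_B(\U).
\end{equation}
The \emph{period morphism} $\alpha^i$ is the $B_{\log}[1/t]$-linear extension of \eqref{per}.

\subsection{Logarithmic charts}

A \emph{chart} is an affinoid $Y=\Spa(R_0[1/p])\times\mathbb D^r$ with boundary $\partial Y=\{z_1\cdots z_r=0\}$. Here $\mathbb D^r$ is the closed unit polydisc, and $R_0$ is $p$-completely \'etale over
$$\OO_C\langle x_0,\dots,x_a,y_1^{\pm1},\dots,y_b^{\pm1}\rangle/(x_0\cdots x_a-\pi),\qquad 0\neq\pi\in\mathfrak m.$$
We give $Y$ the log structure of $\partial Y$.

Fix compatible roots of $\pi$. Adjoining $k!$-th roots of all the coordinates, subject to $\prod x_j^{1/k!}=\pi^{1/k!}$, gives finite Kummer \'etale covers $Y^{(k)}$ of $Y$. Their limit $\widetilde Y$ is log affinoid perfectoid in the sense of \cite[\S5.3]{DLLZ1}, with Galois group $\Gamma\simeq\widehat\Z^{\dim Y}$. The evident model of $Y^{(k)}$ has reduced special fiber, so its ring is $\OO^\circ(Y^{(k)})$. As in \cite[\S3]{CK}, the monomials decompose this ring into eigenspaces for the characters of $\Gamma/k!\Gamma$.

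\begin{lem}\label{cover}
There is a semi-simplicial variety $Y_\bullet\to X$ whose terms are finite disjoint unions of charts, such that $\partial Y_n$ is the preimage of $X-U$ and $Y_\bullet-\partial Y_\bullet\to U$ is an \'eh-hypercover. There is such an object $Y'_\bullet$ for $U'$ and its closure, together with a map $Y'_\bullet\to Y_\bullet$ over $X$.
\end{lem}

\begin{proof}
We construct $Y_0$ by induction on the dimension. We may assume that $X$ is reduced and $U$ is dense. By resolution of singularities \cite{Tem}, a sequence of blowups gives a smooth variety in which the preimage of $X-U$ is a strict normal crossing divisor. It is isomorphic to $X$ outside a nowhere dense Zariski closed subset of $X$, to which the induction hypothesis applies. The smooth variety has a finite \'etale covering family by charts, by Kiehl's tubular neighborhoods \cite[Theorem 1.18]{Kie} and the \'etale local existence of semistable models \cite[Proposition 2.8]{CN1}.

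The higher terms, and $Y'_\bullet$, are obtained by applying this construction to the usual matching objects, which are quasi-compact.
\end{proof}

The towers $\widetilde Y_n$ are not functorial in $n$, so we enlarge them. Let $T_n$ be the fiber product over $Y_n$ of the pullbacks of $\widetilde Y_m$ along all iterated face maps $Y_n\to Y_m$, including the identity. Define $T_n'$ in the same way, with the pullback of $T_n$ as a further factor. All products are taken in the pro-Kummer \'etale sites. The terms of the \v Cech nerves of $T_n\to Y_n$ and $T'_n\to Y'_n$ are log affinoid perfectoid, being pro-finite \'etale over $\widetilde Y_n$ or $\widetilde Y'_n$ \cite[\S5.3]{DLLZ1}.

Let $S_\bullet$ be the resulting diagram of perfectoid algebras. Using $Y_m^{(k)}$ in place of $\widetilde Y_m$ gives a diagram $R^{(k)}_\bullet$ of reduced affinoid algebras. We have $S^+_\bullet/p^n=\varinjlim_kR^{(k)\circ}_\bullet/p^n$, with injective transition maps.

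For a functor $\mathcal F$, we write $\mathcal F(S_\bullet)$ for the mapping fiber from the total complex over $Y_\bullet$ to the total complex over $Y'_\bullet$. Its terms are finite products of values of $\mathcal F$. Put
$$E=B_I(S_\bullet),\qquad E'=B_{I'}(S_\bullet),\qquad M=E/t,\qquad \Phi=[E\xrightarrow{\varphi-1}E'].$$
Thus $M$ is the complex formed by the rings $S$ themselves. Let $M^+\subset M$ be the one formed by the $S^+$.

By purity, the Kummer \'etale cohomology of $Y_n$ with finite constant coefficients is the \'etale cohomology of $Y_n-\partial Y_n$ \cite[\S4.6]{DLLZ1}. Descent and \eqref{ASW} therefore give
\begin{equation}\label{etale}
H^j(\Phi)=V^j.
\end{equation}

\subsection{Removing the boundary}

Period sheaves are acyclic on log affinoid perfectoid objects. So $B(S_\bullet)$ and $B_{\dR}^+(S_\bullet)$ compute the pro-Kummer \'etale cohomology of $\mathbb B$ and $\mathbb B_{\dR}^+$ on $(Y_\bullet,Y'_\bullet)$. They map to the v-cohomology of $\U$ by restriction.

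\begin{defn}\label{fil}
Let $F^r\subset H^i_{B_{\dR}^+}(\U)[1/t]=H^i_v(\U,\mathbb B_{\dR}^+)[1/t]$ be $t^r$ times the image of $H^i(B_{\dR}^+(S_\bullet))$.
\end{defn}

In the setting of \cite{Sha}, this is the filtration of logarithmic $B_{\dR}^+$-cohomology. Over $K$ it is then the tensor product of the logarithmic Hodge filtration with the filtration of $B_{\dR}$ \cite{DLLZ2}. Under the hypothesis of Theorem \ref{main}(3), that theorem shows that $F^r$ is independent of all choices.

The next lemma is the analogue for $\mathbb B$ of results of Shao for $\mathbb B_{\dR}$ \cite[Corollary 1.3]{Sha2} and for integral period sheaves \cite{Sha3}.

\begin{lem}\label{boundary}
The map $H^j(B(S_\bullet))\to H^j_v(\U,\mathbb B)$ is a $t$-isogeny for every $j$.
\end{lem}

\begin{proof}
By the spectral sequence of the hypercover, it suffices to treat one chart $Y$, and we may compute with $\widetilde Y$. Let $A$ be the perfectoid algebra of the tower over $R_0$. Exhaust $Y-\partial Y$ by the affinoids $U_m=\{|z_j|\geq|p|^m\text{ for all }j\}$. The value of $B_J$ on the preimage of $U_m$ in $\widetilde Y$ is
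$$\widehat{\bigoplus}_{a\in\Q^r}B_J(A)\,[\varpi]^{ma^-}[z^\flat]^a,\qquad a^-=\sum_j\max(-a_j,0).$$
Its value on $\widetilde Y$ is the part where all $a_j\geq0$. The quotient is $\bigoplus_jQ_{j,m}$, where $Q_{j,m}$ collects the $a$ whose first negative entry is $a_j$.

Let $\gamma_j\in\Gamma$ be the generator belonging to $z_j$. It multiplies $[z^\flat]^a$ by $[\varepsilon(a_j)]$, where $b\mapsto\varepsilon(b)$ is a character of $\Q$ extending $b\mapsto\varepsilon^b$ on $\Z[1/p]$.

For $b\neq0$, we claim that $t/([\varepsilon(b)]-1)$ lies in $B_J$, with norm bounded by a polynomial in the archimedean absolute value $|b|$. If $b\notin\Z[1/p]$, then $\varepsilon(b)$ reduces to a nontrivial root of unity, so the denominator is a unit of $A_{\inf}$. Otherwise it is a unit multiple of $\varphi^v(\mu)$, where $\mu=[\varepsilon]-1$ and $v=v_p(b)$. For $v\leq0$, this divides $\mu$ in $A_{\inf}$, and $t/\mu\in B$. For $v>0$, we have $t/\varphi^v(\mu)=p^{-v}\varphi^v(t/\mu)$, where $p^v\leq|b|$ and $\varphi^v(t/\mu)\to1$ as $v\to\infty$. This proves the claim.

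The transition map $Q_{j,m+1}\to Q_{j,m}$ is diagonal with entries $[\varpi]^{a^-}$, and these decay exponentially in $|a_j|$. So $t$ times this map is the composite of $\gamma_j-1$ with a continuous equivariant map. It is therefore zero on $H^*(\Gamma,-)$. After taking the derived limit over $m$ and $J$, the cohomology of the cone is killed by $t^2$.
\end{proof}

\section{Ultrapowers and Galois actions}

\subsection{Two lemmas on local fields}

Let $\chi$ be the cyclotomic character, and put $L_\infty=L(\mu_{p^\infty})$. Let $\mathcal L$ be the set of finite extensions $L\subset\overline K$ of $K$ such that $\chi(\G_L)=1+p^{m(L)}\Z_p$ for some $m(L)\geq2$, and such that the normalized trace $\rho:L_\infty\to L$ sends $\OO_{L_\infty}$ into $p^{-1}\OO_L$. For any finite $L_0/K$, the field $L_0(\mu_{p^m})$ lies in $\mathcal L$ for large $m$ (\cite[\S3]{Tat}, \cite[Proposition 4.1.1]{BC}). For $L\in\mathcal L$ and $\sigma\in\G_L$, put
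$$\zeta_L=\zeta_{p^{m(L)}}\in L,\qquad c_L(\sigma)=(\chi(\sigma)-1)/p^{m(L)}\in\Z_p.$$

\begin{lem}\label{tate}
Let $L\in\mathcal L$, let $Q$ be a torsion $\OO_L$-module, and let $v\in Q$. Suppose that $f\in Q\otimes_{\OO_L}\OO_{\overline K}$ satisfies $c_L(\sigma)v+(\sigma-1)f=0$ for all $\sigma\in\G_L$. Then $p^2v=0$.
\end{lem}

\begin{proof}
The element $f$ is fixed by $\G_{L_\infty}$ and is defined over a finite Galois extension $L'$ of $L_\infty$. By \cite[\S3.2]{Tat}, some $z\in\OO_{L'}$ has trace $p$. Hence $pf=\operatorname{Tr}(zf)$ lies in the submodule $Q\otimes\OO_{L_\infty}$. Choose $\sigma$ with $c_L(\sigma)=1$, and apply the $\sigma$-invariant map $1\otimes p\rho$ to $pv+(\sigma-1)pf=0$.
\end{proof}

\begin{lem}\label{coboundary}
For $L\in\mathcal L$, there are $\sigma_L\in\G_L$ and $y_L\in A_{\inf}$ such that $(\sigma_L-1)y_L\equiv[\varepsilon-1]\pmod{p^{m(L)}}$.
\end{lem}

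\begin{proof}
Put $q=p^{m(L)}$. The $\Z_p$-extension $L_\infty(p^{1/p^\infty})$ of $L_\infty$ has a layer $L'$ of degree $q$. Let $\sigma=\sigma_L$ lift a generator of $\operatorname{Gal}(L'/L_\infty)$. The trace between the tilts of the completions of $L'$ and $L_\infty$ is surjective on maximal ideals, since these tilts are perfect. By $p$-adic approximation, it is surjective on the Witt vectors of the maximal ideals. So there is $z\in A_{\inf}$ with $\sigma^qz=z$ and $\sum_{j=0}^{q-1}\sigma^jz=[\varepsilon-1]$. For $y_L=-\sum_{j=0}^{q-1}j\sigma^jz$, we get $(\sigma-1)y_L=[\varepsilon-1]-qz$.
\end{proof}

\subsection{Ultrapowers of Banach complexes}

Fix an ultrafilter $\omega$ on $\mathcal L$ containing every set $\{L\supset L_0\}$. Then $m(L)\to\infty$ along $\omega$.

If $A$ is killed by a power of $p$, let $A^\omega$ be its ultrapower. If $A$ is $p$-complete and torsion-free, put $A^\omega=\lim_n(A/p^n)^\omega$. Inverting $p$ defines the ultrapower of a Banach space. It is the space of bounded families $(x_L)$ modulo those tending to $0$ along $\omega$.

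\begin{lem}\label{banach}
Let $D$ be a complex of $\Q_p$-Banach spaces.

(1) If $D$ is acyclic, so is $D^\omega$.

(2) If $H^j(D)$ is finite dimensional, then $H^j(D)\to H^j(D^\omega)$ is injective. The class of a bounded family of cocycles $(x_L)$ is the image of $\lim_\omega[x_L]\in H^j(D)$.

(3) If $H^j(D)$ and $H^{j+1}(D)$ are finite dimensional, then $H^j(D)=H^j(D^\omega)$.
\end{lem}

\begin{proof}
If $H^j(D)$ is finite dimensional, the open mapping theorem shows that $d^{j-1}$ is strict with closed image, and that $Z^j(D)\simeq H^j(D)\oplus dD^{j-1}$ topologically. Bounded subsets of $H^j(D)$ are relatively compact, and (2) follows. If $d^j$ is also strict, every cocycle of $D^\omega$ is represented by a family of cocycles. This gives (3), and hence (1).
\end{proof}

\subsection{The Galois action}

Put $\mathbf G=\prod_{L\in\mathcal L}\G_L$, as an abstract group. Let $R$ be a reduced affinoid $C$-algebra. Then $R^\circ$ is topologically of finite type over $\OO_C$ \cite[\S6.4.3]{BGR} and flat, so $R^\circ/p^n$ is finitely presented over $\OO_C/p^n=\varinjlim_L\OO_L/p^n$. It therefore descends to $\OO_L/p^n$ for large $L$, and $\G_L$ acts on it. After enlarging $L$, any two descents agree, and any given morphism or element descends.

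Consequently $(g_L)\cdot(x_L)=(g_Lx_L)$ defines an action of $\mathbf G$ on $(R^\circ/p^n)^\omega$. This action is functorial in $R$ and $n$, and it fixes the subring $R^\circ/p^n$.

For each term $S$ of $S_\bullet$, with finite levels $R^{(k)}$, put
$$S^{*+}=\lim_n\varinjlim_k(R^{(k)\circ}/p^n)^\omega,\qquad S^*=S^{*+}[1/p].$$
Then $S\subset S^*\subset S^\omega$. The group $\mathbf G$ acts on the diagram $S^{*+}_\bullet$, fixing $S^+_\bullet$. The algebra $S^*$ contains $C^\omega$, on which $\mathbf G$ acts componentwise.

Both $S^\omega$ and $S^*$ are perfectoid. For $S^\omega$, the bijectivity of Frobenius $S^+/p^{1/p}\to S^+/p$ passes to the ultrapower. For $S^*$, injectivity follows from this. For surjectivity, note that the finitely many generators of $R^{(k)\circ}/p$, and hence all its elements, become $p$-th powers in a single $R^{(k')\circ}/p$.

Let $E^*,E'^*,M^*,M^{*+},\Phi^*$ be the complexes formed with $S^*_\bullet$ in place of $S_\bullet$. The group $\mathbf G$ acts on them and preserves the unit balls given by \eqref{BJ}. It fixes the images of the unstarred complexes. It also fixes $B_I$, and in particular $t$.

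For a perfectoid algebra $S$, put $\Pi=(S^{\flat+})^\omega$. This is a perfect ring with $W(\Pi)=W(S^{\flat+})^\omega$, and its $\varpi$-adic completion is $(S^\omega)^{\flat+}$. Since $[\varpi]$ is nilpotent in $A_J/p^n$, formula \eqref{BJ} applied to $\Pi$ gives $B_J(S^\omega)$. We obtain natural ring homomorphisms $B_J(S^\omega)\to B_J(S)^\omega$, compatible with restriction, $\varphi$ and $\theta$.

\begin{prop}\label{ultra}
The composite $\Phi^*\to\Phi(S^\omega_\bullet)\to\Phi^\omega$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
(1) \emph{The map $M^{*+}/p\to(M^+/p)^\omega$ is an almost quasi-isomorphism.} It suffices to treat one \v Cech nerve over one connected chart $Y$. The cover $T\to Y$ is a torsor under $\Gamma\times\Gamma'$, where $\Gamma'$ is the group of $T\to\widetilde Y$. Let $S$ and $\widetilde S$ be the algebras of $T$ and $\widetilde Y$. On cohomology, our map is
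$$H^j(\Gamma\times\Gamma',S^{*+}/p)\longrightarrow H^j(\Gamma\times\Gamma',S^+/p)^\omega,$$
where both coefficient modules are discrete.

Let $\Delta$ be a finite quotient of $\Gamma'$, and let $e\in\mathfrak m$. By almost purity, the corresponding cover of $\widetilde Y$ carries a power-bounded function $z$, defined at a finite level, with $\operatorname{Tr}_\Delta z\equiv e\pmod p$. Averaging against $z$ shows that $e$ kills the higher cohomology of $\Gamma'$ on $S^+/p$ and on $S^{*+}/p$. It also shows that $e$ multiplies the invariants into $\widetilde S^+/p$ and $\widetilde S^{*+}/p$ respectively. So we may assume $T=\widetilde Y$.

Now $S^+/p=\bigoplus_\psi S_\psi$, where $\psi$ runs over the characters of $\Gamma$ of finite order. Each finite level is a finite subsum, so $S^{*+}/p=\bigoplus_\psi S_\psi^\omega$. The cohomology of $\Gamma$ is computed by Koszul complexes. Hence our map is the injection
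$$\bigoplus_\psi H^j(\Gamma,S_\psi)^\omega\longrightarrow\Big(\bigoplus_\psi H^j(\Gamma,S_\psi)\Big)^\omega.$$
The summand $H^j(\Gamma,S_\psi)$ is killed by all $\psi(\gamma)-1$. So a given $e\in\mathfrak m$ kills all but finitely many summands, and therefore kills the cokernel.

(2) \emph{The map $\Phi^*\to\Phi(S^\omega_\bullet)$ is a quasi-isomorphism.} Let $Q$ be the cone of the map between the complexes formed by the rings $(S^*)^{\flat+}$ and $(S^\omega)^{\flat+}$. It is $\varpi$-complete, so by (1) its cohomology is almost zero. The inclusion $\varpi^{-1}Q\to\varpi^{-p}Q$ is thus zero on cohomology, whereas $\varphi:\varpi^{-1}Q\to\varpi^{-p}Q$ is an isomorphism. So $\varphi-1$ is a quasi-isomorphism between them. The two complexes $P$ are therefore quasi-isomorphic modulo $p$, hence quasi-isomorphic. Now apply \eqref{ASW}.

(3) \emph{The map $\Phi(S^\omega)\to\Phi(S)^\omega$ is a quasi-isomorphism for every $S$.} The map $\varphi-1$ is bijective on $\varpi S^{\flat+}$, hence on $\varpi\Pi$. It is also bijective on $\varpi(S^\omega)^{\flat+}$. Modulo these acyclic subcomplexes, $P(\Pi)/p$ and $P((S^\omega)^{\flat+})/p$ agree. So $P(\Pi)[1/p]\to\Phi(S^\omega)$ is a quasi-isomorphism. Its composite with the map to $\Phi(S)^\omega$ is the ultrapower of \eqref{ASW}, which is a quasi-isomorphism by Lemma \ref{banach}(1).
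\end{proof}

\section{Consequences of finiteness}

Put $A^j=H^j(E)$. Let $A^j_e$ be the kernel of $\varphi-1:A^j[1/t]\to H^j(E')$. It is a $B_e$-module.

\subsection{Finiteness in one degree}

\begin{prop}\label{inj}
Suppose that $V=V^j$ is finite dimensional.

(1) The module $A^j$ has no $t$-torsion, and $V\to A^j\cap A_e^j$ is bijective.

(2) The map $V\otimes B_e\to A_e^j$ is injective, with torsion-free cokernel.

(3) The map $V\otimes B_I/t^n\to A^j/t^n$ is injective for every $n$.
\end{prop}

\begin{proof}
(1) We first show that the boundary map $\partial:H^{j-1}(E')\to V$ vanishes. Take $\sigma_L$ and $y_L$ from Lemma \ref{coboundary}. Then $g=(\sigma_L)\in\mathbf G$ and $y=[\varepsilon-1]^{-1}(y_L)\in B_{I'}(C^\omega)$ satisfy $(g-1)y=1$.

Let $a\in E'^{\,j-1}$ be a cocycle. The image of $\partial(ya)\in H^j(\Phi^*)$ in $H^j(\Phi^\omega)$ is represented by a bounded family of cocycles. By Lemma \ref{banach}(2) and Proposition \ref{ultra}, $V$ embeds in $H^j(\Phi^*)$ and contains $\partial(ya)$. Since $g$ fixes $V$ and $a$,
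$$\partial(a)=\partial((g-1)(ya))=(g-1)\partial(ya)=0.$$

Thus $V=\ker(\varphi-1:A^j\to H^j(E'))$. As $t$ is invertible on $E'$, this kernel contains the $C$-vector space $A^j[t]$. Finite dimensionality over $\Q_p$ forces $A^j[t]=0$.

(2) Let $Q\subset A_e^j$ be a finitely generated $B_e$-submodule which contains the image of $V\otimes B_e$, with torsion quotient. It suffices to show that $V\otimes B_e\to Q$ is bijective. Extend $Q$ to a coherent sheaf $\mathcal Q$ on the curve, whose stalk at $\infty$ is the span of $V$ in $Q\otimes\operatorname{Frac}B_e$.

Let $x\in Q$ be a global section of $\mathcal Q$. Then $fx=\sum f_av_a$ for some $v_a\in V$ and $f,f_a\in B_e$, where $f\neq0$ and the $f_a$ have poles at $\infty$ of order at most the order $h$ of the pole of $f$. So $t^hfx\in A^j$. The element $t^hf\in B_I$ is a unit modulo $t$, and hence acts injectively on $A^j[1/t]/A^j$. Thus $x\in A^j\cap A_e^j=V$.

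We have shown that $H^0(\mathcal Q)=V$. So $\mathcal Q$ has no torsion and no positive slopes. It is generically generated by global sections, so it has no negative slopes either. Hence $\mathcal Q=V\otimes\OO$.

(3) Suppose that $x\in V\otimes C$ maps to zero in $A^j/t$. Lift it to $\tilde x\in V\otimes B^{\varphi=p}$. The image of $t^{-1}\tilde x\in V\otimes B_e$ lies in $A^j\cap A_e^j=V$. By (2), $\tilde x\in tV$, and so $x=0$. This is the case $n=1$. The general case follows because $A^j$ has no $t$-torsion.
\end{proof}

\subsection{Finiteness in two degrees}

\begin{prop}\label{surj}
If $V^i$ and $V^{i+1}$ are finite dimensional, then $V^i\otimes C\to H^i(M)$ is bijective.
\end{prop}

\begin{proof}
Injectivity follows from Proposition \ref{inj}(3), because $A^i/t\subset H^i(M)$. Represent $V=V^i$ by a space of cocycles of $\Phi$. Choose a basis whose image under $\Phi\to E\xrightarrow{\theta}M$ lies in $M^+$, and let $\Lambda\subset M^{+,i}$ be the $\OO_C$-span of this image. Let $v\in M^i$ be a cocycle.

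(1) \emph{Lifting.} Put $\Phi_1=[t^{-1}E\xrightarrow{\varphi-1}E']$. The map $t^{-1}e\mapsto\theta(e)$ gives an exact sequence
$$0\to\Phi\to\Phi_1\to M\to0.$$
There are compatible sequences for the starred complexes and for the ultrapowers. By Proposition \ref{inj}(1), $V^{i+1}$ injects into $H^{i+1}(t^{-1}E)$. So the boundary map $H^i(M)\to V^{i+1}$ is zero.

Let $\zeta=(\zeta_L)\in C^\omega$, which is fixed by $\mathbf G$. The boundary of $\zeta v\in M^{*,i}$ is represented in $\Phi^\omega$ by a bounded family of coboundaries. It vanishes by Lemma \ref{banach}(2) and Proposition \ref{ultra}. Hence $\zeta v$ lifts to a cocycle $w=(t^{-1}e,e')$ of $\Phi_1^*$.

(2) \emph{The Galois variation of the lift.} For $g\in\mathbf G$, the element $(g-1)w$ is a cocycle of $\Phi^*$, bounded independently of $g$. By Lemma \ref{banach}(3) and Proposition \ref{ultra}, $H^i(\Phi^*)=V$. The open mapping theorem gives
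\begin{equation}\label{var}
(g-1)w=a_g+db_g,\qquad a_g\in V,\quad b_g\in\Phi^{*,i-1},
\end{equation}
with $a_g$ and $b_g$ bounded independently of $g$.

The element $\tau=([\varepsilon^{1/p^{m(L)}}])_L$ of $B_I(C^\omega)$ lifts $\zeta$. It satisfies $g\tau=[\varepsilon]^{c(g)}\tau$, where $c(g)=\lim_\omega c_L(g_L)\in\Z_p$. Choose any lift $\tilde v\in E^i$ of $v$, and write $e=\tau\tilde v+t\tilde f$ with $\tilde f\in E^{*,i}$. The first component of $(g-1)w$ is
$$\frac{[\varepsilon]^{c(g)}-1}{t}\,\tau\tilde v+(g-1)\tilde f.$$
Put $f=\theta(\tilde f)$ and apply $\theta$ to \eqref{var}. After multiplying $v$ and $f$ by one power of $p$, we have $v\in M^+$, $f\in M^{*+}$ and
\begin{equation}\label{key}
c(g)\zeta v+(g-1)f\in\Lambda+dM^{*+}\qquad\text{for all }g\in\mathbf G.
\end{equation}

(3) \emph{Passing to a single field.} Fix $n$. Let $M_k\subset M^+/p^n$ be the subcomplex formed by the rings $R^{(k)\circ}/p^n$, so that $M^{*+}/p^n=\varinjlim_kM_k^\omega$. We work modulo $p^n$. Choose $k_0$ such that $v$ and $\Lambda$ lie in $M_{k_0}$ and $f=(f_L)$ lies in $M_{k_0}^\omega$. For $L$ large and $\sigma\in\G_L$, let $\kappa_L(\sigma)$ be the least $k\geq k_0$ such that
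\begin{equation}\label{finite}
c_L(\sigma)\zeta_Lv+(\sigma-1)f_L\in\Lambda+dM_k,
\end{equation}
or $\infty$ if there is none. Choose $g_L$ with $\kappa_L(g_L)\geq\min(m(L),\sup\kappa_L)$.

By \eqref{key} for $g=(g_L)$, the numbers $\kappa_L(g_L)$ are bounded on a set belonging to $\omega$. Since $m(L)\to\infty$, the same holds for $\sup\kappa_L$. Thus there is one $k$ such that, for arbitrarily large $L$, \eqref{finite} holds for all $\sigma\in\G_L$.

Take such an $L$, large enough that $v$, the generators of $\Lambda$ and the maps $M^i_{k_0}\to M^i_k\leftarrow M_k^{i-1}$ descend to $\OO_L$. Then $M_k^i/(\Lambda+dM_k^{i-1})=Q\otimes_{\OO_L}\OO_{\overline K}$ for a torsion $\OO_L$-module $Q$ containing the class of $v$. Lemma \ref{tate}, applied to $\zeta_Lv$, gives
$$p^2v\in\Lambda+dM^++p^nM^+.$$

(4) \emph{Conclusion.} The rescaling in (2) did not depend on $n$. So every cocycle of $M^i$, multiplied by a suitable power of $p$, lies in the closure of $\Lambda+dM^{+,i-1}$. By Baire's theorem this closure is open in $Z^i(M)$. Successive approximation, as in the proof of the open mapping theorem, shows that $(V\otimes C)\oplus M^{i-1}\to Z^i(M)$ is surjective.
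\end{proof}

\section{Applications}

\subsection{The semistable conjecture}

Write $V=V^i$, $D=H^i_{\HK}(\U)$, $\mathcal H=H^i_B(\U)$ and $\mathcal A=H^i(B(S_\bullet))$. Put $B_n=B/\xi^n=B_I/t^n$. By Lemma \ref{boundary} and \S\ref{period}, there are $t$-isogenies in both directions between $\mathcal A$ and $\mathcal H$, and $\mathcal A[1/t]=\mathcal H[1/t]$. By \eqref{HB}, the map $\alpha^i$ is obtained from
$$\beta:V\otimes B[1/t]\longrightarrow\mathcal A[1/t]$$
by the faithfully flat extension $B\to B_{\log}$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
This is an argument of Baer--Specker type. Suppose that $\beta$ is bijective and that a basis of $V$ contains an infinite sequence $v_0,v_1,\dots$. The module $\mathcal A$ is a quotient of the Fr\'echet $B$-module of cocycles. Choose cocycles $x_n$ representing $t^{c_n}v_n$, for suitable $c_n$. Choose a nonzero $s\in B$ which is not a unit in $B[1/t]$.

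For $\lambda_n\in\Q_p^\times$ tending to zero fast enough, all the series $\sum_{n\geq m}\lambda_ns^{n-m}x_n$ converge. The $v_m$-coordinate of the class of $\sum_n\lambda_ns^nx_n$ is then congruent to $\lambda_ms^mt^{c_m}$ modulo $s^{m+1}B[1/t]$. It is therefore nonzero for every $m$. This is impossible for an element of $V\otimes B[1/t]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By Proposition \ref{inj}(3), the map $V\otimes B_n\to\mathcal A/\xi^n$ is injective for every $n$. Since $\bigcap\xi^nB=0$, the map $\beta$ is injective.

Suppose that $\U$ comes from $\U_0$ over $K$. By descent and purity, $\rg_{\et}(\U,\Z/p^n)$ is a complex of discrete $\G_K$-modules. So $V$ is a continuous representation. Put $H=H^i_{\dR}(\U_0)$. It is the solid cokernel of a map of $K$-Fr\'echet spaces. From \eqref{per} and Theorem \ref{bosco}, we obtain maps
$$\beta_n:V(i)\otimes B_n\longrightarrow\mathcal H/\xi^n=H\sol_KB_n.$$
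Their kernels are killed by a power $t^c$ independent of $n$. They are maps of condensed $\G_K$-modules, since they come from morphisms of sheaves and the Poincar\'e lemma over $K$.

Put $W_n=\operatorname{Hom}(V(i),B_n)$, so that $\beta_n$ is an invariant of $W_n\sol_KH$. By Sen theory \cite{Sen}, $H^0(\G_K,W_n)$ and $H^1(\G_K,W_n)$ are finite dimensional. For large $n$, the first of these equals $\operatorname{Hom}_{\G_K}(V(i),B_{\dR}^+)$. Let $h$ be its dimension over $K$.

The coboundary map $W_n/W_n^{\G_K}\to\mathscr C(\G_K,W_n)$ into continuous functions has closed image. It is therefore a split injection of $K$-Banach spaces. Moreover, the $\G_K$-valued points of $W_n\sol_KH$ are the elements of $\mathscr C(\G_K,W_n)\sol_KH$. Indeed, this holds when $H$ is a Fr\'echet space, and both sides are exact in $H$. It follows that $\beta_n\in W_n^{\G_K}\otimes_KH$.

Thus, for large $n$, the map $\beta_n$ factors through $B_n^h$. Comparing lengths gives $(n-c)\dim V\leq nh$, and hence $h\geq\dim V$. So $V$ is de Rham. By Berger's theorem \cite{Ber}, it is potentially semistable.
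\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
(1) \emph{Finiteness of $D$.} The module $\mathcal A/\xi$ embeds in $H^i(M)$, which is $V\otimes C$ by Proposition \ref{surj}. So $\mathcal A/\xi^n$ has length at most $n\dim V$. The module $\mathcal H$ has no $\xi$-torsion, and multiplication by some $t^c$ on $\mathcal H$ factors through $\mathcal A$. Therefore $(n-c)\dim_C\mathcal H/\xi\leq n\dim V$ for all $n>c$. This gives
$$\dim_CH^i_{\dR}(\U)\leq\dim V$$
for the underlying vector space.

The complex $\rg_{\dR}(\U)$ is computed by the de Rham complexes of the quasi-Stein spaces $Y_n-\partial Y_n$ and $Y'_n-\partial Y'_n$. These are complexes of Fr\'echet spaces. By the open mapping theorem, $H^i_{\dR}(\U)=D\sol_{\breve F}C$ is finite dimensional as a solid space. Since $\breve F$ is a direct summand of $C$, the space $D$ is a Banach space, and $\dim_{\breve F}D\leq\dim V$.

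(2) \emph{The isomorphism.} We have $\mathcal H\simeq D\otimes B$. By \cite[Chapter 10]{FF}, the $B_e$-module
$$D_e=\mathcal H[1/t]^{\varphi=1}=(D\otimes B_{\st})^{N=0,\varphi=1}$$
is free of rank $\dim D$, and its base changes to $B[1/t]$ and $B_{\st}$ are $\mathcal H[1/t]$ and $D\otimes B_{\st}$. Consider the maps
$$V\otimes B_e\longrightarrow D_e\longrightarrow A_e^i.$$
The composite is injective by Proposition \ref{inj}(2). So the first map is injective, and its cokernel is torsion by (1). By Proposition \ref{inj}(2) again, the second map lands in $V\otimes B_e$. It is thus a retraction of the first. As $D_e$ is torsion-free, $V\otimes B_e=D_e$.

This proves that $\alpha^i$ is bijective. It also gives the isomorphisms over $B_{\st}$ and $B_{\dR}$, with the stated compatibility with $\varphi$, $N$ and $\G_K$.

(3) \emph{The filtration.} The map $V\otimes B_n\to H^i(E/t^n)$ is injective by Proposition \ref{inj}(3). It is surjective by Proposition \ref{surj} and induction on $n$. Since $A^i$ has no $t$-torsion, the groups $H^{i-1}(E/t^n)=A^{i-1}/t^n$ form a surjective system. Hence $H^i(B_{\dR}^+(S_\bullet))=V\otimes B_{\dR}^+$, which means that $F^r=V\otimes t^rB_{\dR}^+$.

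(4) \emph{The exact sequence.} By (2), (3) and the equality $B_e/\Q_p=B_{\dR}/B_{\dR}^+$, the sequence
$$0\to t^rV\to t^rD_e\to H^i_{B_{\dR}^+}(\U)[1/t]/F^r\to0$$
is exact. For $r\geq i$, \eqref{per} gives $F^r\subset H^i_{B_{\dR}^+}(\U)$. Pull the sequence back to $H^i_{B_{\dR}^+}(\U)/F^r$. The middle term becomes the set of elements of $\mathcal H[1/t]^{\varphi=p^r}$ without a pole at the zero of $\xi$. By Frobenius equivariance these elements have no poles at all. So the middle term is $\mathcal H^{\varphi=p^r}=(D\otimes B_{\st}^+)^{N=0,\varphi=p^r}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{proper}]
Let $X$ be proper. If we omit the \'etale localization in Lemma \ref{cover}, we get hypercovers of $U$ and $U'$ by complements of strict normal crossing divisors in smooth proper varieties. Such complements have finite $\mathbb F_p$-cohomology (\cite{LP}, \cite[\S6.2]{DLLZ1}). So all $H^j_{\et}(\U,\Z_p)$ are finitely generated, and Theorem \ref{main}(3) applies.
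\end{proof}

\subsection{Finiteness in one degree is not enough}

We use the mechanism of \cite{CNS}, namely the variation of a family of elliptic curves. To make $H^1_{\et}$ finite dimensional, we arrange that the curves meet each other.

\begin{proof}[Proof of Theorem \ref{sharp}(1)]
Let $f$ be a cubic form over $\Z_p$ defining a plane curve $Z$ with smooth reduction. Put $X=\{|f|\leq|p|\}\subset\mathbb P^2$, using homogeneous coordinates of norm one. We work over $C$. The de Rham cohomology of the tube $\{|f|<1\}$ is the rigid cohomology of the reduction of $Z$, so it restricts isomorphically to $Z$. Hence $H^1_{\dR}(X)\to H^1_{\dR}(Z)$ is surjective, and $H^1_B(X)$ has rank at least two. It remains to show that $\dim H^1_{\et}(X,\Q_p)\leq1$.

Let $\mathbb D^{10}$ be the unit ball of cubic forms, and put $\mathcal Y=\{(x,h):f(x)+ph(x)=0\}$. The projection $\pi:\mathcal Y\to\mathbb D^{10}$ is a smooth family of cubics. The projection $q:\mathcal Y\to X$ is locally a product with $\mathbb D^9$, so $q^*$ is injective on $H^1(-,\Z/p^n)$.

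We claim that $H^1(X,\Z/p^n)\to H^0(\mathbb D^{10},R^1\pi_*\Z/p^n)$ is injective. Let $c$ be in the kernel. Then $c|_Z=0$, and $q^*c=\pi^*c'$ for a torsor $c'$ on $\mathbb D^{10}$. So $c'$ has a section over the connected variety $q^{-1}(Z)$. This variety is proper over $\mathbb D^{10}$, and surjects onto it by B\'ezout's theorem. It therefore surjects onto a connected component of the torsor. Its fiber over $h=0$ is the connected curve $Z$, so this component has degree one. Thus $c'=0$ and $c=0$.

The $j$-invariant of the family is not constant, so the rank two local system $R^1\pi_*\Q_p$ is not constant over $C$ \cite[\S4]{CNS}. Its global sections have dimension at most one.
\end{proof}

\subsection{Quasi-compactness is needed}

The following construction realizes a mapping telescope as an increasing union of affinoids. It imitates the classical embedding of a solid torus in itself which defines a solenoid.

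\begin{prop}\label{telescope}
Let $\pi_n:Z_n\to Z_{n+1}$, $n\geq0$, be finite \'etale maps of smooth affine $\Q_p$-varieties, with closed embeddings $e_n:Z_n\to\mathbb A^s$. There is a smooth partially proper variety $X$ over $\Q_p$, of dimension $\dim Z_0+s$, such that $H(X_C)=\lim_nH(Z_{n,C})$ for each of the functors $H=H^j_{\et}(-,\Z/p^k)$ and $H=H^j_{\dR}$.
\end{prop}

\begin{proof}
All cohomology is taken over $C$. Put $Q_n=Z_n\times\mathbb A^s$, and let $Q_n(\rho)$ be its intersection with the ball of radius $\rho\in p^{\mathbb N}$. We first show that the pro-system $\{H(Q_n(\rho))\}_\rho$ is isomorphic to the constant system $H(Q_n)=H(Z_n)$.

The algebraic and analytic cohomologies of $Q_n$ agree (\cite[\S3.8]{Hub}, \cite{Kie}) and have finite length. So it suffices to check the Mittag-Leffler condition. For de Rham cohomology, the transition maps factor through overconvergent cohomology, which is finite dimensional \cite{GK}. For \'etale cohomology, the groups are countable, since an affinoid over $\Q_p$ has an essentially countable site of quasi-compact separated \'etale objects. Their $\lim^1$ is finite by the Milnor sequence. A tower of countable groups with countable $\lim^1$ is Mittag-Leffler \cite{Gra}.

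We now choose radii $\rho_n<\rho_n'$ inductively. At stage $n$, consider the functors $H$ with $j,k\leq n$. Take $\rho_n$ so large that $H(Q_n)$ injects into $H(Q_n(\rho_n))$. Take $\rho_n'$ so large that $H(Q_n(\rho_n'))$ has the same image there. For $\lambda_n\in\Q_p^\times$, the map
$$f_n:Q_n\to Q_{n+1},\qquad(x,y)\mapsto(\pi_n(x),\,e_n(x)+\lambda_ny)$$
is \'etale. For distinct $x,x'$ in the ball of radius $\rho'_n$ with $\pi_n(x)=\pi_n(x')$, the norm of $e_n(x)-e_n(x')$ has a positive lower bound, because such pairs form a quasi-compact space. So for small $\lambda_n$, the map $f_n$ is an open immersion on $Q_n(\rho_n')$. We require that $Q_{n+1}(\rho_{n+1})$ contain its image.

Let $X$ be the union of the $Q_n(\rho_n)$ along the $f_n$. It is smooth, and it is partially proper because $\rho_n<\rho'_n$. By construction, the inclusion of $\{H(Z_n),\pi_n^*\}$ in $\{H(Q_n(\rho_n)),f_n^*\}$ is a pro-isomorphism. The Milnor sequence finishes the proof.
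\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(2) and (3)]
For (2), take $Z_n=\mathbb G_m$ and $\pi_n(x)=x^p$. The proof above uses $e_n$ only to exhaust $Z_n$ and to separate the points in the fibers of $\pi_n$. So we may exhaust by annuli and take $s=1$ and $e_n(x)=x$. The transition maps on $H^1$ are multiplication by $p$. Hence $X$ is a surface with $\rg_{\et}(X_C,\Z_p)=\Z_p$ and $H^1_{\dR}(X_C)=C$.

For (3), take $Z_n=\mathrm{SL}_2/\mu_{p^n}$, with $\mu_{p^n}$ in the diagonal torus, the natural projections, and $s=7$. The variety $Z_n$ has the cohomology of a lens space: with $\Z_p$-coefficients it is $\Z_p,0,\Z/p^n,\Z_p$ in degrees $0$ to $3$. The transition maps are surjective in degree $2$ and are multiplication by $p$ in degree $3$. So $H^j_{\et}(X_C,\Z_p)$ is $\Z_p$ for $j=0,2$ and vanishes otherwise, while $H^2_{\dR}(X_C)=0$.

In both cases the assertion on Hyodo--Kato cohomology follows from Theorem \ref{bosco}(2).
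\end{proof}

\end{document}
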